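\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\s{\mathbf{s}}
\def\tS{\widetilde{\Sigma}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\title{On the diameter of large random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed hyperbolic surface of genus $g$, sampled from the Weil--Petersson measure, has diameter $\log g+\log\log g+O(1)$ in probability as $g\to\infty$. The optimal spectral gap only gives the upper bound $(2+o(1))\log g$. We read Mirzakhani's recursion as a peeling exploration and dominate its law, up to a polynomial factor, by the law of an explicit killed exploration. The domination comes from a superharmonic function which bounds the Weil--Petersson volumes for all boundary lengths.
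\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Weil--Petersson random surfaces}

Let $\mathcal M_g$ be the moduli space of closed, connected, oriented hyperbolic surfaces of genus $g\ge2$. In Fenchel--Nielsen coordinates, its Weil--Petersson measure is the Lebesgue measure \cite{Wol}. The total mass $V_g$ is finite, and by \cite{MZ} there is a constant $c>0$ such that
\begin{equation}\label{Vg}
V_g\ge c\,g^{-1/2}\,(2g-3)!\,(4\pi^2)^{2g-3}.
\end{equation}
We denote by $X_g$ a surface sampled from the normalized measure. A systole of a surface $X$ is a shortest closed geodesic. It is simple, and its length satisfies $\sys(X)\le2\log(4g)$, see \cite{Bus}.

A ball of radius $r$ in the hyperbolic plane $\HH$ has area $2\pi(\cosh r-1)\le\pi e^r$, while $X_g$ has area $4\pi(g-1)$. Hence $\diam(X_g)\ge\log(4g-4)$. Mirzakhani \cite{Mir13} proved that $\diam(X_g)\le40\log g$ with probability tending to one, which left the problem of finding the true constant. Later progress went through an inequality of Magee \cite{Mag} between the diameter and the spectral gap. In this way Wu and Xue \cite{WX} obtained $(4+o(1))\log g$, and the gap $1/4-o(1)$ of Anantharaman and Monk \cite{AM} gives $(2+o(1))\log g$. That gap is optimal, so the inequality cannot give more. We know of no better upper bound.

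\subsection{Main results}

We show that the constant is $1$, and we determine the diameter up to a bounded error.

\begin{theorem}\label{main}
The sequence $\big(\diam(X_g)-\log g-\log\log g\big)_{g\ge2}$ is tight. More precisely:
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $g$ large enough,
$$\P\big(\diam(X_g)>\log g+\log\log g+C_\varepsilon\big)\le\varepsilon.$$
\item There are $c,C>0$ such that, for all $g$ large enough,
$$\P\big(\diam(X_g)<\log g+\log\log g-C\big)\le e^{-c\sqrt g}.$$
\end{enumerate}
\end{theorem}

Taking $\varepsilon=1/2$ gives a deterministic statement.

\begin{corollary}\label{minimal}
There is a constant $C$ such that $\min_{X\in\mathcal M_g}\diam(X)\le\log g+\log\log g+C$ for all $g\ge2$.
\end{corollary}

Budzinski, Curien and Petri \cite{BCP1} proved that this minimum is $(1+o(1))\log g$, using random gluings of pairs of pants. We understand that Mathien and Petri have since reduced the error to a constant multiple of $\log\log g$.

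\subsection{A killed exploration}

The strategy comes from Kammerer's work \cite{Kam} on $3/2$-stable planar maps. There, a marked edge is opened into a boundary from which a peeling exploration starts. The law of the exploration is a Doob transform, so it can be compared with a simpler law through a ratio of harmonic functions (Lemma 2.5 and Section 6 of \cite{Kam}). This ratio is evaluated only at the first and last steps. However long the exploration, the comparison then costs a polynomial factor, which a first moment bound on the diameter can afford.

We open $X_g$ along a systole and remove pairs of pants one at a time, following the generalized McShane identity of \cite{Mir07}. The harmonic function is now a Weil--Petersson volume. It is not explicit, and the usual large genus approximation holds only for boundary lengths $o(\sqrt g)$, whereas we need lengths up to order $g$. But the comparison only requires a \emph{superharmonic} function which is sharp, up to a polynomial factor, at the initial state. We construct one in Proposition \ref{super}. Its Doob transform is a killed exploration with explicit transitions, and it dominates the true exploration (Proposition \ref{domination}).

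For the upper bound, we explore around two points for about $\sqrt{g\log g}$ steps and conclude by a birthday argument. For the lower bound, we explore a ball of radius $\log g-O(1)$ and then find a ball of radius $\log\log g-O(1)$ in its complement.

\subsection{Discussion}

Theorem \ref{main} is the analogue of the theorem of Bollob\'as and Fernandez de la Vega \cite{BF} on random regular graphs, and the birthday argument goes back to them. It was adapted in \cite{BCP1,BCP2,Mat} to surfaces built from a random graph, where the graph supplies the Markov property. See \cite{Lio} for recent progress on distances in high genus triangulations.

The likeness between Mirzakhani's recursion and the peeling of maps \cite{Bud} is well known. Our superharmonic function is modelled on the integrand of a large genus formula predicted by Saad, Shenker and Stanford \cite{SSS}. We control the number of boundary components by peeling the shortest one, as Aggarwal \cite{Agg} does for intersection numbers. The upper bound uses the spectral gap theorem of Hide, Macera and Thomas \cite{HMT}, only through the growth of balls (Lemma \ref{growth}). That lemma is close to arguments of \cite{GK,NS}. The lower bound uses no spectral input. We do not prove that the tight sequence of Theorem \ref{main} converges in law.

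Throughout, $c$ and $C$ are positive absolute constants which may change from line to line, $c_\sigma$ and $C_\sigma$ depend only on $\sigma$, balls are closed, and $g$ is large.

\section{The boundary length process}

In this section we study the evolution of the boundary lengths along the exploration. It involves no geometry. We construct the superharmonic function, and then estimate the killed process that it defines.

\subsection{Mirzakhani's kernel}

A \emph{state} is a tuple $\s=(\chi;L_1,\dots,L_n)$, where $\chi$ and $n$ are integers with $1\le n\le3\chi$ and $L_1,\dots,L_n>0$. We add a terminal state $\varnothing$, for which $\chi=n=0$. We write $S=L_1+\dots+L_n$. Let $V_{g,n}(L_1,\dots,L_n)$ be the Weil--Petersson volumes, with $V_{0,3}=1$ and $V_{1,1}(L)=(L^2+4\pi^2)/48$. We set $Z(\varnothing)=1$ and
$$Z(\s)=L_1\cdots L_n\sum\prod_I V_{g_I,|I|}\big((L_j)_{j\in I}\big).$$
The sum is over the partitions of $\{1,\dots,n\}$ into blocks $I$, and over the genera $g_I\ge0$ such that the numbers $2g_I-2+|I|$ are positive and add up to $\chi$.

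For $u,a,x\in\R$, let
\begin{equation}\label{defF}
G(u)=\log(1+e^{-u/2}),\qquad F_a(x)=G(x-a)-G(x+a)=\frac12\int_{x-a}^{x+a}\frac{dt}{1+e^{t/2}}.
\end{equation}
Fix a state $\s\neq\varnothing$ and an index $i$, and write $L=L_i$. The measure $K_i(\s,d\omega)$ is carried by the following \emph{moves} $\omega$, each of which lowers $\chi$ by one.
\begin{itemize}
\item[(S)] A \emph{split} replaces $L$ by two lengths $x,y>0$, with weight $F_L(x+y)\,dx\,dy$.
\item[(M)] For $j\ne i$, a \emph{merge} replaces $L,L_j$ by $x>0$, with weight $L_j\big(F_L(x-L_j)+F_L(x+L_j)\big)\,dx$.
\item[(P)] For $j<k$ different from $i$, the lengths $L,L_j,L_k$ are deleted, with weight $LL_jL_k$.
\item[(T)] The length $L$ is deleted, with weight $LV_{1,1}(L)$.
\end{itemize}
We denote the result by $\s'$ and discard the move if $\s'$ is not a state. Primes always refer to $\s'$. Mirzakhani's recursion \cite{Mir07}, written for surfaces which may be disconnected, says that $Z$ is harmonic:
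\begin{equation}\label{harmonic}
Z(\s)=\int K_i(\s,d\omega)\,Z(\s').
\end{equation}
Its geometric meaning is recalled in Proposition \ref{markov}.

The \emph{increment} of a move is $u=S'-S$. The \emph{gap length} is $F_L(x+y)$ for a split and $F_L(x-L_j)+F_L(x+L_j)$ for a merge. Since $F_L$ is decreasing and $1/(1+e^{u/2})\le G(u)$, in both cases
\begin{equation}\label{gap}
\frac12\int_u^{u+2L}\frac{dt}{1+e^{t/2}}=F_L(L+u)\le\text{gap length}\le2F_L(L+u)\le2(1\wedge L)\,G(u).
\end{equation}

For $z\in(0,1/2)$ we set
$$\delta=\frac12-z,\qquad h_z(L)=2\sinh(zL),\qquad\lambda_j=L_j\coth(zL_j),\qquad U(z)=\frac1\pi\int_0^zt\sin(2\pi t)\,dt.$$
The quantity $\lambda_j$ increases with $L_j$, and $L_j\vee(1/z)\le\lambda_j\le L_j+1/z$. We have $U'\le2z^2$ and $U\le2z^3/3$. Since $U'$ is comparable to $z^2\delta$ and $U$ to $z^3$, there is $C_0\ge1$ such that
\begin{equation}\label{C0}
C_0^{-1}\,\delta/z\le U'(z)/U(z)\le C_0\,\delta/z.
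\end{equation}

\begin{lemma}\label{transform}
For all $z\in(0,1/2)$ and $j\ne i$,
\begin{align*}
\iint_{\R_+^2}F_L(x+y)h_z(x)h_z(y)\,dx\,dy&\le\frac{\lambda_i+1/\delta}{U'(z)}\,h_z(L),\\
L_j\int_0^\infty\big(F_L(x-L_j)+F_L(x+L_j)\big)h_z(x)\,dx&\le\frac{\lambda_j}{U'(z)}\,h_z(L)h_z(L_j).
\end{align*}
\end{lemma}

\begin{proof}
An integration by parts gives
$$\int_\R G(u)e^{zu}\,du=\frac1{2z}\int_\R\frac{e^{zu}\,du}{1+e^{u/2}}=\frac{\pi}{z\sin(2\pi z)}=\frac1{U'(z)}.$$
Since $F_a(x)+F_a(-x)=a$, it follows that for all $a\in\R$,
\begin{equation}\label{laplace}
\int_0^\infty F_a(x)h_z(x)\,dx=\int_\R F_a(x)e^{zx}\,dx-\frac az=\frac{h_z(a)}{U'(z)}-\frac az.
\end{equation}
We have $F_L(x-L_j)+F_L(x+L_j)=F_{L+L_j}(x)+F_{L-L_j}(x)$ and $h_z(L+L_j)+h_z(L-L_j)=2\cosh(zL_j)h_z(L)$. So \eqref{laplace} gives the second inequality, after dropping the term $-2LL_j/z$.

For the first one, $\int_0^th_z(x)h_z(t-x)\,dx=(\partial_z-1/z)h_z(t)$. Applying $\partial_z-1/z$ to \eqref{laplace}, the double integral equals
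$$\frac{h_z(L)}{U'(z)}\Big(\lambda_i+2\pi\cot(2\pi\delta)-\frac2z\Big)+\frac{2L}{z^2}.$$
It remains to use $2\pi\cot(2\pi\delta)\le1/\delta$ and $h_z(L)/U'(z)\ge L/z$.
\end{proof}

\subsection{A superharmonic function}

Fix once and for all an integer $n_0$ such that
\begin{equation}\label{n0}
\frac2{n_0}+\frac{2+2\sqrt{C_0}}{\sqrt{n_0}}\le10^{-5}.
\end{equation}
A state is \emph{free} if $n<n_0$ and \emph{forced} otherwise, and we use the same words for the moves made from it. In a free state every index is \emph{allowed}. In a forced state, $i$ is allowed only if $L_i=\min_jL_j$. We set
$$m=\chi+n_0,\qquad b=b(n,m)=\prod_{k=1}^n100\Big(1+\frac k{\sqrt m}\Big),\qquad A=m^\alpha(m+b),$$
where $\alpha=b(n_0,1)+n_0^2$ is an absolute constant, and
$$\Phi_z(\s)=m!\,A\,\delta^{-n_0}\,U(z)^{-m}\prod_{j=1}^nh_z(L_j),\qquad\Phi(\s)=\min_{0<z<1/2}\Phi_z(\s).$$
The minimum exists because $\Phi_z(\s)\to\infty$ at both ends of the interval (at $0$, use $n<3m$). From now on, $z=z(\s)$ is the smallest minimizer. The derivative vanishes there, so
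\begin{equation}\label{critical}
\Lambda:=\frac{n_0}\delta+\sum_{j=1}^n\lambda_j=m\,\frac{U'(z)}{U(z)}.
\end{equation}
We define the transformed kernel
\begin{equation}\label{defQ}
Q_i(\s,d\omega)=K_i(\s,d\omega)\,\frac{\Phi_{z(\s)}(\s')}{\Phi(\s)}\ \ge\ K_i(\s,d\omega)\,\frac{\Phi(\s')}{\Phi(\s)}.
\end{equation}

\begin{proposition}\label{super}
If $i$ is allowed, then $Q_i(\s,\cdot)$ has total mass at most $1$. It gives mass at most $10^{-4}$ to the moves (P) and (T) together, and mass at most $1/200$ to the splits if $\s$ is forced. Moreover, $Z(\s)\le\Phi(\s)$ for every state $\s$.
\end{proposition}

\begin{proof}
Write $Q_i=(A'/A)\,\nu$, where
$$\nu(d\omega)=\frac{U(z)}m\,\frac{\prod_jh_z(L'_j)}{\prod_jh_z(L_j)}\,K_i(\s,d\omega).$$
By \eqref{critical} we have $U/m=U'/\Lambda$, so Lemma \ref{transform} gives
\begin{equation}\label{nuSM}
\nu(\mathrm S)\le\frac{\lambda_i+1/\delta}\Lambda,\qquad\nu(\mathrm M)\le\sum_{j\ne i}\frac{\lambda_j}\Lambda,\qquad\text{hence}\qquad\nu(\mathrm S)+\nu(\mathrm M)\le1.
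\end{equation}
From $h_z(L)\ge2zL\vee(zL)^3/3$ and $U\le2z^3/3$ we get $\nu(\mathrm P)\le n(n-1)/m$ and $\nu(\mathrm T)\le1/m$. In particular $\nu(\mathrm P)+\nu(\mathrm T)\le n^2/m$.

Since $n'\le3(m-1)$, we have $b'=b(n',m-1)\le e^{3/2}b(n',m)\le5b(n',m)$. Therefore
\begin{equation}\label{bratio}
\frac{b'}b\le500\Big(1+\frac{2n}{\sqrt m}\Big)\ \text{for (S)},\qquad\frac{b'}b\le\frac1{20}\ \text{for (M), (T)},\qquad\frac{b'}b\le\frac{5\cdot10^{-6}\,m}{n(n-1)}\ \text{for (P)}.
\end{equation}
As $b\ge100^n$ and $m\ge n_0\ge10^{10}$, this already shows that
$$Q_i(\mathrm P)+Q_i(\mathrm T)\le\frac{n^2}{m+100^n}+5\cdot10^{-6}+\frac1{20m}\le10^{-4}.$$

Suppose that $\s$ is free. Then $b'\le b(n_0,1)$, and by the choice of $\alpha$ the mass of $Q_i$ is at most
$$\Big(1-\frac1m\Big)^\alpha\Big(1+\frac{b(n_0,1)}m\Big)\Big(1+\frac{n_0^2}m\Big)\le1.$$

Suppose now that $\s$ is forced, so that $\lambda_i/\Lambda\le1/n$. By definition $\delta\Lambda\ge n_0$. By \eqref{C0}, \eqref{critical} and $\Lambda\ge n/z$, we also have $\delta\Lambda\ge z\Lambda^2/(C_0m)\ge n^2/(C_0m)$. The geometric mean of these two bounds gives $\delta\Lambda\ge n\sqrt{n_0/(C_0m)}$. By \eqref{nuSM} and \eqref{n0},
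$$\Big(1+\frac{2n}{\sqrt m}\Big)\nu(\mathrm S)\le\frac1n+\frac2{\sqrt m}+\frac1{n_0}+2\sqrt{\frac{C_0}{n_0}}\le10^{-5}.$$
Since $A'/A\le1\vee(b'/b)$, we get $Q_i(\mathrm S)\le1/200$. We also get $\int b'\,d\nu\le(1/200+2/20+5\cdot10^{-6})\,b\le b/2$. As $n^2\le b/2$,
$$\int(m-1+b')\,d\nu\le m+n^2+b/2\le m+b,$$
so $Q_i$ has mass at most $1$ in this case too.

By \eqref{defQ}, it follows that $\int K_i(\s,d\omega)\Phi(\s')\le\Phi(\s)$ for every allowed index. Since $\Phi(\varnothing)\ge1$, the inequality $Z\le\Phi$ follows from \eqref{harmonic} by induction on $\chi$.
\end{proof}

\subsection{Estimates for the killed process}

A move is \emph{regular} if it is a merge or a free split, and its increment is at least $10$. A state is \emph{light} if $g\le\chi\le2g$, $n\le\eta g$ and $S\le\eta g$, where the absolute constant $\eta$ is fixed by the next lemma.

\begin{lemma}\label{onestep}
There is $\eta\in(0,1)$ such that, for every light state and every allowed index $i$:
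\begin{enumerate}[(i)]
\item $z\ge1/4$ and $\delta\ge c\,(g^{-1/2}\vee S/g)$;
\item on $\R_+$, the increment has a density under $Q_i$ which is at most $C(1+u)e^{-\delta u}$;
\item $Q_i(\text{the move is not regular})\le1/100$;
\item for all $t\ge0$, $Q_i(\text{the move is not regular, or }u<10+t)\le1-e^{-1-t/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g\le m\le3g$. By \eqref{C0} and \eqref{critical}, $m\delta/C_0\le z\Lambda\le n_0/\delta+S+n$. If $\eta\le1/(16C_0)$, this rules out $\delta\ge1/4$. Then $n_0/\delta+S\le\Lambda\le4C_0m\delta$, which proves (i).

As $z\ge1/4$, we have $c(1\wedge x)e^{zx}\le h_z(x)\le e^{zx}$. By \eqref{gap}, the density of the increment under $\nu$ is at most $Cg^{-1}(1+L_j)G(u)e^{zu}$ for a merge with $j$, and at most $Cg^{-1}(L+|u|)G(u)e^{zu}$ for a split. By \eqref{bratio}, $A'/A$ is at most $1$ for a merge and at most $C(n\wedge\sqrt g)$ for a split. Moreover $nL\le n_0S$, because $i$ is allowed. Hence, on splits and merges,
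\begin{equation}\label{density}
Q_i(u\in du)\le C\Big(\frac{S+n}g+\frac{|u|}{\sqrt g}\Big)G(u)e^{zu}\,du,
\end{equation}
where $C$ does not depend on $\eta$. The function $G(u)e^{zu}$ is at most $e^{-\delta u}$ for $u\ge0$ and at most $(1+|u|)e^{-|u|/4}$ for $u\le0$. The moves (P) and (T) have negative increments, so (ii) follows. By \eqref{density} and Proposition \ref{super}, the mass in (iii) is at most $1/200+10^{-4}+C(\eta+g^{-1/2})$. This gives (iii) for $\eta$ small enough.

Finally, $F_L(x+t)\ge e^{-t/2}F_L(x)$ by \eqref{defF}, and $h_z$ is increasing. The change of variable $x\mapsto x+t$ thus shows that
$$Q_i(\text{regular and }u\ge10+t)\ge e^{-t/2}\,Q_i(\text{regular}).$$
If $q\le1/100$ denotes the mass in (iii), the mass in (iv) is at most $q+(1-e^{-t/2})(1-q)=1-(1-q)e^{-t/2}$.
\end{proof}

By a \emph{killed process} we mean a sequence of states $(\s_k)$ adapted to some filtration, which evolves as follows. At time $k$ an allowed index $i$ is chosen as a function of the past. The next move is then drawn from $Q_i(\s_k,\cdot)$, and the process is killed with the remaining probability. We always start from $\s_0=(2g-2;\ell,\ell)$ with $\ell\le2\log(4g)$.

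Let $\mathcal R_N$ be the event that $\s_0,\dots,\s_N$ are light and that at least $N/3$ of the first $N$ moves are both free and regular.

\begin{proposition}\label{typical}
There is an absolute constant $\varepsilon_0\in(0,1)$ such that, for every killed process and every integer $N\in[\sqrt g,\varepsilon_0g]$, the probability that the process survives $N$ moves and $\mathcal R_N$ fails is at most $e^{-c\sqrt g}$.
\end{proposition}

\begin{proof}
We take $\varepsilon_0\le\eta/2$. Up to time $N$, a state can then fail to be light only because $S>\eta g$. Suppose that this first happens at time $k\le N$, and let $j<k$ be the last time at which $S\le\eta g/2$. There are two possibilities.

The first is that the move made at time $j$ has increment larger than $\eta g/4$. By Lemma \ref{onestep} (i) and (ii), and a union bound over $j$, this has probability at most $e^{-c\sqrt g}$.

The second is that the moves made at times $j+1,\dots,k-1$ have total increment larger than $\eta g/4$. These moves start from light states with $S>\eta g/2$. In such states $\delta\ge2\theta$ for an absolute constant $\theta>0$, so $\int e^{\theta u}dQ_i\le C_1$ for an absolute constant $C_1\ge2$. By Markov's inequality and a union bound over $j$ and $k$, this possibility has probability at most $N^2C_1^Ne^{-\theta\eta g/4}$. This is at most $e^{-cg}$ if $\varepsilon_0\log C_1\le\theta\eta/8$.

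Let $I$ be the number of moves, among the first $N$, which start from a light state and are not regular. By Lemma \ref{onestep} (iii), the expectation of $e^I$ is at most $e^{N/50}$. So $I\le N/10$ outside an event of probability $e^{-2N/25}$.

Assume that the process survives, that all its states are light and that $I\le N/10$. Let $J$ be the number of free regular moves. The $N-I-J$ forced regular moves are merges and lower $n$ by one, and no move raises $n$ by more than one. Hence $0\le2+I+J-(N-I-J)$, so that $J\ge2N/5-1\ge N/3$.
\end{proof}

\section{The peeling exploration starting from a systole}

We now give the moves their geometric meaning, compare the exploration of $X_g$ with a killed process, and collect the geometric properties of a single step.

\subsection{Peeling a surface with boundary}

For a state $\s$, let $\mathcal Y(\s)$ be the moduli space of compact oriented hyperbolic surfaces of Euler characteristic $-\chi$, whose boundary consists of labelled closed geodesics $\beta_1,\dots,\beta_n$ of lengths $L_1,\dots,L_n$, each with a marked point. The surfaces may be disconnected, but have no closed component. The marked point and the orientation identify $\beta_j$ with $\R/L_j\mathbb Z$. Let $\vol$ be the Lebesgue measure in Fenchel--Nielsen coordinates, where the position of each marked point counts as one more twist. Its total mass is $Z(\s)$.

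Let $Y\in\mathcal Y(\s)$, and suppose that the component of $Y$ containing $\beta_i$ is neither a pair of pants nor a one-holed torus. Consider the embedded pairs of pants $P\subset Y$ with geodesic sides, one of which is $\beta_i$. A side is \emph{old} if it is part of $\partial Y$ and \emph{new} otherwise. We use the generalized McShane identity in the geometric form in which it is proved in \cite[Sections 3 and 4]{Mir07}.
\begin{itemize}
\item If $P$ has two new sides, of lengths $x$ and $y$, its \emph{seam} is the simple arc of $P$ which is orthogonal to $\beta_i$ at both ends. Each end lies in an interval of $\beta_i$ of length $F_L(x+y)$, called a \emph{gap}.
\item If the sides of $P$ are $\beta_i$, $\beta_j$ and a new side of length $x$, its seam is the simple common perpendicular from $\beta_i$ to $\beta_j$ in $P$. It starts in a gap of length $F_L(x-L_j)+F_L(x+L_j)$.
\item The position of a gap relative to the seam depends only on the side lengths of $P$. As $P$ varies, the gaps are disjoint and cover $\beta_i$ up to a set of length zero.
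\end{itemize}
In the notation of \cite{Mir07}, the two lengths are $\frac12\mathcal D(L,x,y)$ and $\mathcal R(L,L_j,x)$. In the first case, once one of the two gaps is selected, we let the seam start in that gap. We denote by $\tau\in(0,L)$ the length of the segment of $\beta_i$ which runs in the positive direction from the start of the seam to its end. We call $x$ the length of the new side homotopic to the union of this segment and the seam. The two gaps thus correspond to the two orderings of the new sides.

To \emph{peel} $Y$ at a point $p\in\beta_i$ is to remove the pair of pants $P$ one of whose gaps contains $p$. If the component of $\beta_i$ is a pair of pants or a one-holed torus, then $P$ is that whole component. In all cases $P$ has area $2\pi$. We mark each new side at the foot of its simple common perpendicular with $\beta_i$ in $P$, and obtain a surface $Y'\in\mathcal Y(\s')$.

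The \emph{step} $\omega$ records $P$ together with the parametrization of its old sides. For a split, it consists of $x$, $y$ and the position of the start of the seam. For a merge, it consists of $j$, $x$ and the positions of the two ends of the seam. Let $K_p(\s,d\omega)$ be the Lebesgue measure in these parameters, restricted to the steps whose gap contains $p$. When $P$ is a whole component, $K_p$ is the measure $\vol$ for $P$. Integrating out the positions, we see that the image of $K_p$ on moves is $K_i$.

\begin{proposition}[after \cite{Mir07}]\label{markov}
Fix $\s$, $i$ and $p\in\R/L_i\mathbb Z$. Peeling at $p$ is defined for almost every $Y\in\mathcal Y(\s)$, and the map $Y\mapsto(\omega,Y')$ sends $\vol$ to $K_p(\s,d\omega)\vol(dY')$.
\end{proposition}

\begin{proof}
For every $Y$, peeling is defined at almost every point of $\beta_i$. Since $\vol$ is invariant under rotations of the marked point of $\beta_i$, Fubini's theorem gives the first claim.

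The second claim is the unfolding of \cite[Section 7]{Mir07}. Consider the space of surfaces $Y$ with a distinguished gap of $\beta_i$. It covers $\mathcal Y(\s)$, away from the surfaces for which $P$ is a whole component, and there are no automorphisms because of the marked points. Cutting along the new sides identifies this space with the space of all pairs $(\omega,Y')$, with no constraint involving $p$. Take Fenchel--Nielsen coordinates for a pants decomposition containing $P$. The lengths of the new sides and the twists at the old sides are the parameters of $\omega$. The twists along the new sides are the positions of the new marked points of $Y'$. So the lifted measure is the Lebesgue measure for $\omega$ times $\vol(dY')$. The part where the distinguished gap contains $p$ projects injectively onto the set of surfaces whose peeling is a split or a merge. When $P$ is a whole component, the product structure holds by definition.
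\end{proof}

\subsection{Comparison with the killed exploration}

Given $X_g$, let $v$ be a uniform unit vector tangent to a systole. Cutting along this oriented geodesic, of length $\ell$, and marking both copies of the base point of $v$, we obtain a surface $Y_0\in\mathcal Y(2g-2;\ell,\ell)$. Successive peelings produce steps $\omega_1,\omega_2,\dots$ and surfaces $Y_1,Y_2,\dots$

The \emph{explored region} $\Sigma_k\subset X_g$ is the union of the systole and of the first $k$ pieces removed. It is connected and has area $2\pi k$. For $k\ge1$ it is a subsurface with geodesic boundary $\partial\Sigma_k=\partial Y_k$. Fix a unit vector at a point $o\in\HH$, and consider the orientation-preserving covering $\HH\to X_g$ which sends it to $v$. Let $\tS_k$ be the component of the preimage of $\Sigma_k$ which contains $o$. It is a closed convex set. The surface $\Sigma_k$, the set $\tS_k$ and the projection $\tS_k\to\Sigma_k$ are determined by $\ell,\omega_1,\dots,\omega_k$.

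An \emph{algorithm} chooses the point of $\partial Y_k$ to be peeled as a measurable function of $\ell,\omega_1,\dots,\omega_k$. In a forced state, our algorithms always choose the marked point of a shortest boundary component. So we only describe their free steps. To peel at a point of $\partial\tS_k$ means to peel at its projection, on the left side of the systole if $k=0$. Ties are broken by a fixed measurable rule.

Given an algorithm, let $\Q_\ell$ be the law of the sequence of steps drawn successively from
$$Q_p(\s,d\omega)=K_p(\s,d\omega)\,\Phi_{z(\s)}(\s')/\Phi(\s),$$
and killed with the remaining probability. Under $\Q_\ell$ the states form a killed process, and $\Sigma_k$ is defined by gluing the pieces. The next result plays the role of \cite[Lemma 2.5]{Kam}.

\begin{proposition}\label{domination}
There is an absolute constant $C_2$ such that, for every algorithm, every $N\le g$ and every measurable set $E$ of sequences $(\ell,\omega_1,\dots,\omega_N)$,
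$$\P(E)\le g^{C_2}\sup_{\ell\le2\log(4g)}\Q_\ell(E),$$
where under $\Q_\ell$ the event $E$ includes survival for $N$ steps.
\end{proposition}

\begin{proof}
Let $K^N$ be the product of the kernels $K_p$ along the first $N$ steps. By Proposition \ref{markov}, the inequality $Z\le\Phi$ and \eqref{defQ},
$$\vol(E)=\int_EZ(\s_N)\,dK^N\le\Phi(\s_0)\int_E\prod_{k=1}^N\frac{\Phi(\s_k)}{\Phi(\s_{k-1})}\,dK^N\le\Phi(\s_0)\,\Q_\ell(E).$$
By the same unfolding as above, cutting sends the Weil--Petersson measure times arc length, on surfaces with a unit vector tangent to a simple closed geodesic, to $d\ell\vol(dY_0)$. The vectors tangent to a systole of length $\ell$ have total length $2\ell$. Hence
$$\P(E)\le\frac1{V_g}\int_0^{2\log(4g)}\Phi(2g-2;\ell,\ell)\,\Q_\ell(E)\,\frac{d\ell}{2\ell}.$$
We have $U(1/2)=1/(4\pi^2)$ and $U'(1/2-\delta)\le\delta$, so $U(1/2-\delta)\ge1/(4\pi^2)-\delta^2/2$. Evaluating $\Phi_z$ at $\delta=g^{-1/2}$ gives
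$$\Phi(2g-2;\ell,\ell)\le g^C\,(2g)!\,(4\pi^2)^{2g}\sinh^2(\ell/2).$$
We conclude with \eqref{Vg}.
\end{proof}

\subsection{Geometry of a step}

\begin{lemma}\label{pants}
Consider a split or a merge at $p$, with pair of pants $P$, increment $u$ and seam of length $d$.
\begin{enumerate}[(i)]
\item Every geodesic arc of $P$ which has both ends on old sides, and is not contained in a side, has length at least $u/2$. In particular $d\ge u/2$.
\item If $u\ge10$, the seam starts within distance $1/10$ of $p$ along $\beta_i$, and the universal cover of $P$ contains a half-disc of radius $1/2$ centred at any given lift of $p$.
\item If $u\le11$ and the old sides have length at least $\sigma$, then $d\le C_\sigma$.
\item For a split with $u\ge0$, we have $|\tau-x|\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed geodesic minimizes length in its free homotopy class.For a split, this gives $x\le\tau+d$ and $y\le L-\tau+d$. Since $x+y=L+u$, we obtain $u\le2d$ and (iv). For a merge, it gives $x\le L+L_j+2d$, so again $u\le2d$.

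A shortest arc as in (i) is orthogonal to the boundary, and it is simple by the usual cut-and-paste argument. It is therefore the seam or, for a merge, the simple arc from one old side to itself which separates the two other sides. If this last arc has length $d'$, then $x\le(L\vee L_j)+d'$, so $u\le d'$. This proves (i).

If $u\ge10$, the gap has length at most $2G(10)<1/10$ by \eqref{gap}. The universal cover of $P$ is convex. It contains a line covering $\beta_i$ and a perpendicular segment of length $d\ge5$. Their closed convex hull contains the half-disc of radius $\operatorname{arcsinh}(\tanh d)>6/10$ centred at the foot of the segment. This proves (ii).

Finally, the formulas for right-angled hexagons and pentagons \cite[Chapter 2]{Bus} give, for a merge and for a split respectively,
$$\cosh d=\frac{\cosh\frac x2+\cosh\frac L2\cosh\frac{L_j}2}{\sinh\frac L2\sinh\frac{L_j}2},\qquad
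\sinh^2\frac d2=\frac{\cosh^2\frac x2+\cosh^2\frac y2+2\cosh\frac x2\cosh\frac y2\cosh\frac L2}{\sinh^2\frac L2}.$$
Both right-hand sides are at most $C_\sigma$ under the assumptions of (iii).
\end{proof}

\begin{corollary}\label{packing}
Suppose that some regular steps, made at distinct times $k$, are peeled at points $\tilde p_k\in\partial\tS_k$. Then a ball of $\HH$ of radius $r$ contains $\tilde p_k$ for at most $13e^r$ of these times.
\end{corollary}

\begin{proof}
The half-disc at $\tilde p_k$ given by Lemma \ref{pants} (ii) lies in $\tS_{k+1}$, and its interior does not meet $\tS_k$. So these half-discs have disjoint interiors. Each has area $\pi(\cosh\frac12-1)>2/5$, and those with centre in the ball lie in a ball of area at most $\pi e^{r+1/2}$.
\end{proof}

The next lemma bounds from below the probability of a short connection to a prescribed part $D$ of the boundary. We write $|D|$ for the length of $D$.

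\begin{lemma}\label{hit}
Let $\sigma\in(0,1)$, and let $\s$ be a free light state whose lengths are all at least $\sigma$. For every boundary point $p$ and every Borel subset $D$ of the boundary,
$$Q_p\big(\s,\{P\text{ contains a path of length at most }C_\sigma\text{ from }p\text{ to }D\}\big)\ge c_\sigma\,\frac{|D|-1}g.$$
\end{lemma}

\begin{proof}
We consider only the splits and merges with $u\in[10,11]$ whose new lengths are at least $1$. Their gap length is at least $c\sigma$ by \eqref{gap}. As $\s$ is free, $b$ and $b'$ are bounded, so $A'/A\ge1/2$. As $z\ge1/4$, we have $U(z)\ge c$, and $h_z(x)\ge ce^{zx}$ for $x\ge1$. Hence $Q_p\ge(c/g)K_p$ on these steps.

Among them, the merges with $j$ whose seam ends in $D$ have $K_p$-measure at least $c\sigma|D\cap\beta_j|$. The splits with $x\in[1,L)$ and $p+x\in D$ have $K_p$-measure at least $c\sigma(|D\cap\beta_i|-1)$. In both cases, by Lemma \ref{pants}, one goes from $p$ to $D$ along the boundary and the seam with a path of length at most $2d+1\le C_\sigma$.
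\end{proof}

\section{Distance between two targets}\label{targets}

We prove here that the projections of two fixed points of $\HH$ are at distance at most $\log g+\log\log g+O(1)$. On a good event for $X_g$, the probability of the contrary is smaller than any prescribed power of $1/g$.

\subsection{Growth of balls}

Let $\sigma\in(0,1)$. A surface $X=\Gamma\backslash\HH$ of genus $g$ is \emph{$\sigma$-good} if:
\begin{enumerate}[(a)]
\item $\sys(X)\ge\sigma$;
\item $\diam(X)\le40\log g$;
\item every nonzero eigenvalue of the Laplacian is at least $1/4-(\log g)^{-2}$;
\item for every $\tilde w\in\HH$, the elements $\gamma\in\Gamma$ with $d(\tilde w,\gamma\tilde w)\le c_*\log g$ lie in one cyclic subgroup.
\end{enumerate}
Mirzakhani \cite[Section 4]{Mir13} proved that (a) fails for $X_g$ with probability at most $C\sigma^2$, and that (b) holds with probability tending to one. Hide, Macera and Thomas \cite{HMT} proved that the spectral gap of $X_g$ is at least $1/4-O(g^{-c})$ with probability tending to one, which implies (c). Property (d) holds with probability tending to one, for some absolute constant $c_*>0$, by the results of Monk and Thomas \cite{MT} on tangle-free surfaces. Thus
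\begin{equation}\label{good}
\limsup_{g\to\infty}\P(X_g\text{ is not }\sigma\text{-good})\le C\sigma^2.
\end{equation}

\begin{lemma}\label{growth}
There is an absolute constant $\kappa\in(0,1)$ such that, if $X$ is $\sigma$-good, then $\area B_X(w,R)\ge\kappa\sigma e^R$ for all $w\in X$ and all $R\in[\frac13\log g,\log g]$.
\end{lemma}

\begin{proof}
Fix a smooth even probability density $\varphi$ supported in $[-1,1]$. For $r\ge2$, the function $\mathbf 1_{[-r,r]}*\varphi$ has Fourier transform $f_r(t)=2\hat\varphi(t)\sin(rt)/t$. The radial kernel with Selberg transform $f_r$ is
$$k_r(\rho)=\frac1{\sqrt2\,\pi}\int_\rho^\infty\frac{\varphi(a-r)}{\sqrt{\cosh a-\cosh\rho}}\,da,$$
see \cite[Chapter 9]{Bus}. Since $\cosh a-\cosh\rho\ge ce^a(1\wedge(a-\rho))$ for $a\ge1\vee\rho$, we have $0\le k_r\le Ce^{-r/2}\mathbf 1_{[0,r+1]}$.

Let $\tilde w$ be a lift of $w$. The function $\Psi_r=\sum_{\gamma\in\Gamma}k_r(d(\gamma\tilde w,\cdot))$ on $X$ is supported in $B_X(w,r+1)$. Its integral is $f_r(\mathrm i/2)$, which is comparable to $e^{r/2}$. Let $(\phi_j)_{j\ge0}$ be an orthonormal basis of real eigenfunctions, with eigenvalues $1/4+t_j^2$ and $\phi_0$ constant. Then
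\begin{equation}\label{parseval}
\|\Psi_r\|_2^2=\frac{f_r(\mathrm i/2)^2}{4\pi(g-1)}+\sum_{j\ge1}f_r(t_j)^2\phi_j(w)^2.
\end{equation}

Suppose first that $2r+2\le c_*\log g$. If two balls of $\HH$ of radius $r+1$ have centres at distance $a$, their intersection lies in the ball about the midpoint whose radius has hyperbolic cosine $\cosh(r+1)/\cosh(a/2)$. So it has area at most $Ce^{r-a/2}$. By unfolding, and then by (d) and (a),
$$\|\Psi_r\|_2^2\le C\sum_{\gamma:\ d(\tilde w,\gamma\tilde w)\le2r+2}e^{-d(\tilde w,\gamma\tilde w)/2}\le C\sum_{k\in\mathbb Z}e^{-|k|\sigma/2}\le\frac C\sigma.$$

Now let $q=\lceil4/c_*\rceil$ and $r=(R-1)/q$, so that the last bound applies to $r$. For real $t$ we have $|\sin(qrt)|\le q|\sin(rt)|$. By (c), the other parameters $t_j$ with $j\ge1$ are imaginary with $|t_j|\le1/\log g$, and then $\sinh(qr|t_j|)\le2qr|t_j|\le2q\sinh(r|t_j|)$. So \eqref{parseval} gives
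$$\|\Psi_{R-1}\|_2^2\le Ce^R/g+4q^2\|\Psi_r\|_2^2\le C/\sigma.$$
By the Cauchy--Schwarz inequality, $\area B_X(w,R)\ge(\int\Psi_{R-1})^2/\|\Psi_{R-1}\|_2^2\ge c\sigma e^R$.
\end{proof}

\subsection{Joining the two targets}

\begin{proposition}\label{two}
For all $\sigma\in(0,1)$ and $M\ge1$, there is $C(\sigma,M)$ such that the following holds for $g$ large enough. If $\tilde w_1,\tilde w_2\in B_\HH(o,40\log g)$ are deterministic points and $w_1,w_2$ are their projections to $X_g$, then
$$\P\big(X_g\text{ is }\sigma\text{-good and }d(w_1,w_2)>\log g+\log\log g+C(\sigma,M)\big)\le g^{-M}.$$
\end{proposition}

\begin{proof}
Let $T\ge1$ be a constant, to be chosen at the end, and set
$$N=\lceil T\sqrt{g\log g}\rceil,\qquad R=\log\frac N{100},\qquad R'=\log\frac{4\pi N}{\kappa\sigma}.$$
Note that $R'-R$ depends only on $\sigma$. Let $\Omega\subset\HH$ be the union of the segments $[o,\tilde w_1]$ and $[o,\tilde w_2]$ and of the ball $B_\HH(\tilde w_2,R)$.

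\emph{The algorithm.} The first phase lasts as long as $\Omega\not\subset\tS_k$. During this phase the connected set $\Omega$ meets $\partial\tS_k$, and at free steps we peel at a point of $\Omega\cap\partial\tS_k$. In the second phase, at free steps we peel at a point $\tilde p_k$ of $\partial\tS_k$ closest to $\tilde w_1$. We write $D_k\subset\partial\Sigma_k$ for the projection of $\partial\tS_k\cap B_\HH(\tilde w_2,R'+1)$.

Cover the two segments by unit balls. By Corollary \ref{packing}, the first phase contains at most $13e^R+C\log g\le N/6$ free regular steps. So, on $\mathcal R_N$, at least $N/6$ of the first $N$ steps are free steps of the second phase.

\emph{The boundary near the targets.} Assume that $X_g$ is $\sigma$-good, and let $k<N$ be a time in the second phase. All the boundary lengths are at least $\sigma$. By Lemma \ref{growth}, the balls of radius $R'$ in $X_g$ have area at least $4\pi N$, whereas $\area\Sigma_k\le2\pi N$. In particular $B_\HH(\tilde w_1,R')\not\subset\tS_k$, so that
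\begin{equation}\label{near}
d(\tilde w_1,\tilde p_k)\le R'.
\end{equation}
We claim that
\begin{equation}\label{long}
|D_k|\ge2\sigma e^{-(R'-R+1)}N.
\end{equation}
Let $D_k^-$ be the projection of $\partial\tS_k\cap B_\HH(\tilde w_2,R')$. Choose a maximal subset of $D_k^-$ whose points are at mutual distance at least $\sigma$ along $\partial\Sigma_k$. The open boundary arcs of length $\sigma$ centred at these points are disjoint and contained in $D_k$, so there are at most $|D_k|/\sigma$ of them.

Take a point of $B_{X_g}(w_2,R')\setminus\Sigma_k$, and lift from $\tilde w_2$ a shortest path which joins $w_2$ to it. The lift leaves $\tS_k$, and does so at distance at least $R$ from $\tilde w_2$ since $\Omega\subset\tS_k$. So the point is within distance $R'-R$ of $D_k^-$. Therefore a set of area at least $2\pi N$ is covered by at most $|D_k|/\sigma$ balls of radius $R'-R+1$. This gives \eqref{long}.

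\emph{The birthday argument.} Call a free step of the second phase an \emph{attempt} if it starts from a light state whose lengths are all at least $\sigma$, and \eqref{long} holds. This depends only on $\ell$ and the previous steps. The attempt \emph{succeeds} if the event of Lemma \ref{hit} occurs with $D=D_k$. Let $E$ be the event that the first $N$ steps include at least $N/6$ attempts and that none of them succeeds. By Lemma \ref{hit}, and since $Q_p$ has mass at most $1$,
$$\Q_\ell(E)\le(1-c_\sigma N/g)^{N/6}\le g^{-c_\sigma T^2/6}.$$
Propositions \ref{typical} and \ref{domination} then give
$$\P(E\cup\mathcal R_N^c)\le g^{C_2}\big(g^{-c_\sigma T^2/6}+e^{-c\sqrt g}\big),$$
which is at most $g^{-M}$ if $T=T(\sigma,M)$ is large enough.

If $X_g$ is $\sigma$-good and $\mathcal R_N\setminus E$ occurs, then some attempt succeeds. By \eqref{near} and the definition of $D_k$,
$$d(w_1,w_2)\le R'+C_\sigma+(R'+1)\le\log g+\log\log g+C(\sigma,M).\qedhere$$
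\end{proof}

\section{Diameter of $X_g$}

We now prove Theorem \ref{main}. The upper bound is a first moment estimate based on Proposition \ref{two}. The lower bound uses another algorithm and does not depend on Section \ref{targets}.

\subsection{Upper bound}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $\mathcal N$ be a maximal $1$-separated subset of $B_\HH(o,40\log g)$. It has at most $Cg^{40}$ points. If $X_g$ is $\sigma$-good, then by (b) each of its points is within distance $1$ of the projection of $\mathcal N$. Applying Proposition \ref{two} with $M=81$ to all pairs of points of $\mathcal N$, we get
$$\P\big(X_g\text{ is }\sigma\text{-good and }\diam(X_g)>\log g+\log\log g+C(\sigma,81)+2\big)\le C/g.$$
We conclude by \eqref{good}, choosing $\sigma$ small in terms of $\varepsilon$.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Set
$$N=\lfloor\varepsilon_0g\rfloor,\qquad R_1=\log\frac N{100},\qquad R_2=\log\frac{\log g}{500},$$
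so that $R_1+R_2\ge\log g+\log\log g-C$.

\emph{The algorithm.} In a first phase, at free steps we peel at a point of $\partial\tS_k$ closest to $o$, until $B_\HH(o,R_1)\subset\tS_k$. Let $\Sigma^*$ be the explored region at that time. By Corollary \ref{packing}, this phase contains at most $13e^{R_1}\le N/6$ free regular steps.

We then run successive \emph{trials}, each of which starts at the next free step. A step made at time $k$ during a trial comes with a number $t_k\ge0$, determined by the past. The trial \emph{fails}, and stops, unless this step is regular with increment $u\ge10+t_k$.
\begin{itemize}
\item The initial step is peeled at the marked point of $\beta_1$, and has $t_k=4R_2$. If the trial does not fail there, let $w$ be the point of the seam at distance $R_2$ from its start, measured along the seam. It exists by Lemma \ref{pants} (i). Fix a lift $\tilde w\in\tS_{k+1}$.
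\item At later times $k$, let $\rho_k=d(\tilde w,\partial\tS_k)$, which is non-decreasing in $k$. If $\rho_k\ge R_2$, the trial \emph{succeeds}. Otherwise we set $t_k=2(R_2-\rho_k)$, whether the step is free or forced. If it is free, we peel at a point of $\partial\tS_k$ closest to $\tilde w$.
\end{itemize}
After a success, the algorithm continues in an arbitrary way.

\emph{A success gives two distant points.} We claim that, after the initial step of a trial and as long as it has not failed, every path in $\Sigma_k$ from $w$ to $\Sigma^*$ has length at least $R_2$.

Just after the initial step, such a path has to reach an old side of the pair of pants $P$ which contains $w$. In the universal cover of $P$, the boundary line where the seam starts is at distance $R_2$ from $\tilde w$. By Lemma \ref{pants} (i), the other lifts of old sides are at distance at least $u/2\ge2R_2$ from this line, hence at least $R_2$ from $\tilde w$.

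Suppose that the claim holds at time $k$, and consider a shortest path in $\Sigma_{k+1}$ from $w$ to $\Sigma^*$. It is a geodesic with both ends in $\Sigma_k$. If it stays in $\Sigma_k$, we are done. Otherwise it travels a distance at least $\rho_k$ before leaving $\Sigma_k$, and then crosses the new pair of pants from an old side to an old side. By Lemma \ref{pants} (i), its length is at least $\rho_k+u/2\ge R_2$. This proves the claim.

When the trial succeeds, every path of $X_g$ which starts at $w$ and has length less than $R_2$ stays in $\Sigma_k$. So $w$ is at distance at least $R_2$ from $\Sigma^*$ in $X_g$. Since $\Sigma^*$ contains the ball of radius $R_1$ about the base point of $v$, we obtain $\diam(X_g)\ge R_1+R_2$.

\emph{The cost of a trial.} Call $1+t_k/2$ the \emph{cost} of a step. The initial, second and last steps of a trial cost at most $3+4R_2$ together. All the remaining steps are regular. By Corollary \ref{packing}, for each integer $j\ge0$, at most $13e^{R_2-j}$ of the remaining free steps have $\rho_k\le R_2-j$. So the remaining free steps cost at most
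$$13e^{R_2}\sum_{j\ge0}(j+2)e^{-j}\le54e^{R_2}.$$
A free step leads to a state with $n\le n_0$, and a regular forced step is a merge. So each remaining forced step comes just after a non-initial free step, whose cost is at least as large. Altogether, the total cost of a trial is at most
$$4+5R_2+108e^{R_2}\le\tfrac14\log g.$$
In particular, a trial has at most $\frac14\log g$ steps.

\emph{Some trial succeeds.} We work under $\Q_\ell$, and stop the exploration at time $N$, or earlier if it is killed or reaches a state which is not light. A trial interrupted in this way without having failed is not counted as a failure.

By Lemma \ref{onestep} (iv), conditionally on the past, a step causes no failure with probability at least $e^{-(1+t_k/2)}$. Along a trial, the exponential of the cost accumulated so far, multiplied by the indicator that the trial has not failed, is therefore a submartingale. It starts at $1$ and is bounded by $g^{1/4}$. Hence each trial fails with conditional probability at most $1-g^{-1/4}$.

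Suppose that the exploration survives $N$ steps, that $\mathcal R_N$ holds and that no trial has succeeded by time $N$. Then at least $N/6$ free steps belong to trials, so at least $N/(2\log g)$ trials have failed. This has $\Q_\ell$-probability at most
$$(1-g^{-1/4})^{N/(2\log g)}\le e^{-\sqrt g}.$$
By Propositions \ref{typical} and \ref{domination},
$$\P\big(\diam(X_g)<R_1+R_2\big)\le g^{C_2}\big(e^{-\sqrt g}+e^{-c\sqrt g}\big),$$
which proves the result after decreasing $c$.
\end{proof}

\end{document}
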